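\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remarks}[theorem]{Remarks}
\newtheorem{question}[theorem]{Question}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newc\iffalse\fi
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\bi}{\mathbf{i}}
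\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sys}{\operatorname{sys}}
\newcommand{\norm}[1]{\left\|#1\right\|}

\begin{document}
\title{Weighted Diophantine approximation on self-similar fractals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mu$ be a self-similar measure on the real $m\times n$ matrices which is not carried by an affine hyperplane. We prove that, for any given weights, $\mu$-almost every matrix has an equidistributed orbit under the corresponding diagonal flow on the space of lattices. No separation condition is needed, and the weights need not be related to the maps defining $\mu$. In particular, the weighted badly approximable matrices and the weighted Dirichlet improvable matrices are $\mu$-null.
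\end{abstract}
\maketitle

\section{Introduction}
\subsection{Preface}
How well a matrix is approximated by rationals depends on how the errors in its rows, and the sizes of the denominators, are weighed against each other. Each choice of weights has its own class of badly approximable matrices and its own class of Dirichlet improvable ones. These classes are Lebesgue null, and one would like to know for which fractal measures they are null as well. Size and regularity do not decide this, since the badly approximable numbers contain Ahlfors regular sets of dimension arbitrarily close to $1$. Some structure has to be used, and self-similar measures are the basic test case.

For equal weights this case is well understood. Simmons and Weiss \cite{SW} proved that almost every point of an irreducible self-similar measure on $\bR^m$ has an equidistributed orbit in the space of lattices. They also treated matrices, for similarities of the form $Y\mapsto AYB+C$. Effective equidistribution and analogues of Khintchine's theorem were obtained by Khalil and Luethi \cite{KL} and by B\'enard, He and Zhang \cite{BHZ}. These works rest on an exact identity. The flow with equal weights expands all the entries at one rate, so it undoes the contraction of a similarity, and the orbit becomes a random walk.

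Unequal weights destroy this identity. Take the planar set of points whose base $4$ digits lie in $\{(0,0),(1,0),(0,1)\}$, and the weights $(\frac13,\frac23)$. When the flow brings a small copy of this set to unit size, it has flattened it almost into a line. One can restore the identity by passing to self-affine measures whose contraction rates match the weights, as in the work of Prohaska, Sert and Shi \cite{PSS}; see also H.~Zhang \cite{Z} for effective results on measures of product type. Aggarwal and Gorodnik \cite{AG} upgrade effective equidistribution from one flow to a cone of flows and deduce weighted Khintchine--Schmidt theorems. For arbitrary weights, quantitative non-divergence shows that friendly measures are strongly extremal \cite{KLW}, and that for them Dirichlet's theorem cannot be improved by a sufficiently small constant \cite{KW}. As far as we know, it was open, already in the plane, whether the weighted badly approximable vectors are null for an arbitrary irreducible self-similar measure and arbitrary weights.

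In this paper we answer this question affirmatively in all dimensions, by proving that typical orbits equidistribute. The main outside ingredients are Ratner's measure classification \cite{R} and the non-divergence estimate of Kleinbock and Margulis \cite{KM}.

\subsection{Diophantine classes}
Fix $m,n\ge1$, put $d=m+n$, and let $M$ be the space of real $m\times n$ matrices. \emph{Weights} are positive numbers $r_1,\dots,r_m,s_1,\dots,s_n$ with $\sum r_i=\sum s_j$. For $Y\in M$, $c>0$ and $t\ge0$ consider the system
\begin{equation}\label{system}
|(Yq+p)_i|<ce^{-r_it}\quad(1\le i\le m),\qquad |q_j|<ce^{s_jt}\quad(1\le j\le n)
\end{equation}
in the unknown $(p,q)\in\bZ^m\times\bZ^n$, $(p,q)\ne0$.

\begin{definition}
The matrix $Y$ is badly approximable with weights $(r,s)$ if, for some $c>0$, the system \eqref{system} has no solution for any $t\ge0$. It is Dirichlet improvable with weights $(r,s)$ if, for some $c<1$, the system has a solution for all large $t$. We denote these classes by $\mathrm{BA}(r,s)$ and $\mathrm{DI}(r,s)$.
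\end{definition}

Let $G=\SL_d(\bR)$ and $\Gamma=\SL_d(\bZ)$. Let $X=G/\Gamma$ be the space of unimodular lattices and $m_X$ its invariant probability measure. Put
\[
a_t=\diag(e^{r_1t},\dots,e^{r_mt},e^{-s_1t},\dots,e^{-s_nt}),\qquad
u(Y)=\begin{pmatrix}I_m&Y\\0&I_n\end{pmatrix}.
\]
Then \eqref{system} has a solution exactly when the lattice $a_tu(Y)\bZ^d$ contains a nonzero vector of supremum norm less than $c$.

\subsection{Statements of results}
Fix any inner product on $M$ and let $\cO$ be its orthogonal group. Let $I$ be a finite set, let $(p_i)_{i\in I}$ be a positive probability vector, and let
\[
\phi_i(Y)=e^{-\tau_i}O_iY+b_i,\qquad \tau_i>0,\quad O_i\in\cO,\quad b_i\in M.
\]
The associated \emph{self-similar measure} is the unique probability measure satisfying $\mu=\sum p_i(\phi_i)_*\mu$. We denote its support by $K$, and call $\mu$ \emph{non-degenerate} if $K$ lies in no affine hyperplane.

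\begin{theorem}\label{main}
Let $\mu$ be a non-degenerate self-similar measure on $M$, let $(r,s)$ be any weights and let $x_0\in X$. Then for $\mu$-almost every $Y$ and every $f\in C_c(X)$,
\[
\lim_{T\to\infty}\frac1T\int_0^Tf(a_tu(Y)x_0)\,dt=\int_Xf\,dm_X .
\]
\end{theorem}

\begin{corollary}\label{null}
For $\mu$ as above and any weights, $\mu(\mathrm{BA}(r,s))=\mu(\mathrm{DI}(r,s))=0$.
\end{corollary}

Since all weights are allowed, one may integrate over them. This gives a quantitative form of Littlewood's conjecture on the fractal. We write $\langle y\rangle$ for the distance from $y$ to $\bZ$.

\begin{corollary}\label{littlewood}
Let $\mu$ be a non-degenerate self-similar measure on $\bR^m$. For $\mu$-almost every $y$ and every $\eps>0$,
\[
\liminf_{N\to\infty}\ (\log N)^{-m}\,\#\{1\le q\le N: q\langle qy_1\rangle\cdots\langle qy_m\rangle<\eps\}>0 .
\]
\end{corollary}

Here is the plan of the proof. Although the orbit is not a random walk, its limit measures come from stationary measures of a Markov chain, which moves only along the flow and along the most expanded entries of $Y$ (\S\ref{sec main}). This chain is in general not uniformly expanding, and it does not see the other entries at all. Those entries are used in \S\ref{sec avoid} to show that typical lattices for the limit measures satisfy a Diophantine condition. In \S\ref{sec rigid} we show that a stationary measure with this property can only produce $m_X$.

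\begin{remarks}\quad
\begin{enumerate}
\item Non-degeneracy cannot simply be dropped. If $n=1$ and $K$ lies in a rational affine hyperplane, then $a_tu(Y)\bZ^d$ diverges for every $Y\in K$.
\item For $n=1$ the set $\mathrm{BA}(r,s)$ is hyperplane absolute winning \cite{BNY}. Under the open set condition it therefore meets $K$ in a set of full dimension \cite{BFKRW}, which by Corollary \ref{null} has measure zero.
\item The rotations $O_i$ need not respect the matrix structure of $M$. For $m,n\ge2$ this goes beyond the setting of \cite{SW} even when the weights are equal.
\item The argument in Lemma \ref{drift} is a form of the exponential drift of Benoist and Quint \cite{BQ}, started from a pair of points on one stable leaf as in Eskin--Mirzakhani \cite{EM} and Eskin--Lindenstrauss \cite{EsL}. The use of two scales in \S\ref{sec avoid} is in the spirit of the work of Solan and Wieser \cite{SoW} on curves.
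\end{enumerate}
\end{remarks}

\section{Preliminaries}\label{sec prelim}
This section fixes notation and collects the tools. Lemmas \ref{good}, \ref{expansion}, \ref{stabilizer} and \ref{neutral} are variants of known facts, and they are proved in Appendix \ref{appendix}.

\subsection{The flow}
Rescaling the weights only changes the speed of the flow, so we assume that $\max r_i+\max s_j=1$. Write $\fg=\mathfrak{sl}_d(\bR)=\bigoplus_\chi\fg_\chi$, where $\Ad(a_t)$ acts on $\fg_\chi$ by $e^{\chi t}$. All the $\chi$ lie in $[-1,1]$. Let $\fu^+$ and $\fu^-$ be the sums over $\chi>0$ and $\chi<0$, let $U^\pm=\exp\fu^\pm$, and let $L$ be the centralizer of $\{a_t\}$ in $G$.

We identify $M$ with the upper right block of $\fg$. Then $\fg_1\subset M$, and \emph{$u(\fg_1)$ is central in $U^+$}. Moreover,
\begin{equation}\label{flatten}
a_tu(Y)a_{-t}=u(A_tY),\qquad e^{-t}A_t\longrightarrow\pi\quad(t\to\infty),
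\end{equation}
where $A_t=\Ad(a_t)|_M$ and $\pi:M\to\fg_1$ is the coordinate projection.

Let $E\subset\bR^d$ be the most expanded eigenspace of $a_1$. It is spanned by the images of the matrices in $\fg_1$. Put $\fp=\{v\in\fg:vE\subset E\}$, a proper subspace of $\fg$. We write $\sys(x)$ for the length of a shortest nonzero vector of $x\in X$. By Mahler's criterion the sets $\{\sys\ge\eta\}$ are compact. The metric on $X$ comes from a right invariant metric on $G$.

\subsection{Self-similar measures}
From now on $\mu$ is non-degenerate. Let $\Omega=I^\bN$, with the shift $\sigma$ and the measure $\bP=p^{\bN}$. For a word $\bi=i_1\dots i_k$ put $\phi_\bi=\phi_{i_1}\circ\dots\circ\phi_{i_k}$, $\tau_\bi=\sum_j\tau_{i_j}$ and $K_\bi=\phi_\bi(K)$, and let $[\bi]\subset\Omega$ be the corresponding cylinder. The coding map $Y(\om)=\lim_k\phi_{\om_1\dots\om_k}(0)$ sends $\bP$ to $\mu$. We set $t_k=\tau_{\om_1\dots\om_k}$ and $\bar\tau=\sum p_i\tau_i$, so that $t_k/k\to\bar\tau$ almost surely.

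\begin{lemma}[cf.\ \cite{KLW,BHZ}]\label{good}
The set $K$ is Zariski dense in $M$. For each $k$ there are $C,\alpha>0$ such that every polynomial $f$ of degree at most $k$ satisfies
\[
\mu\{|f|<\eps\sup\nolimits_K|f|\}\le C\eps^\alpha\qquad(\eps>0).
\]
\end{lemma}

In particular $\sup_K|f|$ is a norm on the polynomials of degree at most $k$.

\subsection{Representations and non-divergence}
A \emph{test representation} is a nontrivial irreducible algebraic representation $V$ of $G$ defined over $\bQ$, together with a $\Gamma$-invariant lattice $V_\bZ$ of rational vectors and a Euclidean norm for which $V_\bZ$ has covolume $1$. Examples are $\bR^d$ and $\fg$.

Each $\bigwedge^jV$ is a direct sum over $\bQ$ of absolutely irreducible representations. We fix such a decomposition and call its nontrivial summands the \emph{constituents} of $\bigwedge V$. A constituent is a test representation, its lattice being the projection of $\bigwedge^jV_\bZ$. A \emph{proper multivector} is a nonzero product $\Delta=v_1\wedge\dots\wedge v_j$ with $v_i\in V_\bZ$ and $0<j<\dim V$. Since $V$ is irreducible, such a $\Delta$ is not fixed by $G$. Hence \emph{a proper multivector has a nonzero component in some constituent}.

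\begin{lemma}[cf.\ \cite{KW,Shi}]\label{expansion}
For a test representation $V$ there is $c>0$ such that $\sup_{Y\in K}\norm{a_tu(Y)v}\ge ce^{ct}\norm v$ for all $v\in V$ and $t\ge0$.
\end{lemma}

\begin{theorem}[Quantitative non-divergence]\label{KM}
Given $D$ and $k$ there are $C,\alpha>0$ with the following property. Let $h:M\to\SL_D(\bR)$ be a polynomial map of degree at most $k$ and let $\bi$ be a word. Suppose that $\sup_{Y\in K_\bi}\norm{h(Y)\Delta}\ge1$ for all proper multivectors $\Delta$ of $\bZ^D$. Then
\[
\bP\big(\sys(h(Y(\om))\bZ^D)<\eps\ \big|\ [\bi]\big)\le C\eps^\alpha\qquad(\eps>0).
\]
\end{theorem}

This is the estimate of \cite{KM} in its version for Besicovitch spaces (\cite{KT}, \cite[Theorem 2.2]{K}), applied on $\Omega$ with the usual ultrametric. The balls are the cylinders, and $\bP$ is doubling. The functions $\norm{h(Y(\om))\Delta}$ are $(C,\alpha)$-good by Lemma \ref{good}, applied to the polynomials $\norm{h(\phi_\bi(\cdot))\Delta}^2$.

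\subsection{Leafwise measures}\label{leafwise}
Let $B$ be a compact metric space, and let $U^+$ act on the second factor of $B\times X$. Let $\lambda$ be a probability measure on $B\times X$, invariant and ergodic under a measurable flow of the form $T_t(b,x)=(T_tb,a_tx)$. By recurrence, almost every point has trivial stabilizer in $U^+$. Let $\Psi(\zeta)$ be the leafwise measure of $\lambda$ at $\zeta$, a Radon measure on $U^+$ \emph{considered up to a positive scalar}. We need the following standard properties (see \cite[\S6]{EL} and \cite[\S4]{BQ}).
\begin{enumerate}[(L1)]
\item If $h\in U^+$ and both $\zeta$ and $h\zeta$ lie in a certain conull set, then $\Psi(\zeta)=\Psi(h\zeta)h$.
\item For each $t$, $\Psi(T_t\zeta)=a_t\Psi(\zeta)a_{-t}$ almost everywhere.
\item If in some coordinates $\lambda$ is a product measure and $U^+$ acts only on the first factor, then $\Psi$ depends only on the first factor.
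\item The measure $\lambda$ is invariant under a closed subgroup $W<U^+$ if $\Psi(\zeta)$ is almost surely left invariant under $W$ as a measure.
\end{enumerate}

\begin{lemma}[cf.\ \cite{EK,BQ}]\label{stabilizer}
Suppose that for a set of $\zeta$ of positive measure there is $h\in U^+\setminus\{1\}$ with $\Psi(\zeta)h=\Psi(\zeta)$. Then $\lambda$ is invariant under a nontrivial closed connected subgroup of $U^+$ which is normalized by $\{a_t\}$.
\end{lemma}

\begin{theorem}[Ratner \cite{R}; see also \cite{Sh}]\label{ratner}
Let $W<G$ be a connected unipotent subgroup. Every $W$-invariant ergodic probability measure on $X$ is the homogeneous measure on a closed orbit $g\mathbf H(\bR)^\circ\Gamma$, where $\mathbf H$ is an algebraic $\bQ$-subgroup of $\SL_d$ with $g^{-1}Wg\subset\mathbf H(\bR)$.
\end{theorem}

\subsection{Entropy}
We write $H$ for Shannon entropy and $\mathrm I$ for mutual information. The next lemma expresses the principle, familiar from \cite{LY}, that neutral directions carry no entropy.

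\begin{lemma}\label{neutral}
Let $(\xi_k,c_k)_{k\in\bZ}$ be a stationary process, where $\xi_k$ takes countably many values, $H(\xi_0)<\infty$, and $c_k$ takes values in a Lie group. Suppose that $c_k^{-1}c_{k-1}$ is a measurable function of $(\xi_j)_{j\ge k}$. Let $\cF_k$ be the $\sigma$-algebra generated by $c_k$ and $(\xi_j)_{j>k}$. Then
\[
\mathrm I(\xi_1,\dots,\xi_N;\cF_N)=o(N).
\]
\end{lemma}

\section{Proofs of Theorem \ref{main} and its corollaries}\label{sec main}
\subsection{Preparations}
Write $y_t=y_t(\om)=a_tu(Y(\om))x_0$. Let $V$ be a test representation of dimension $D$ and let $V_0\ne V$ be a real subspace. For $x=g\Gamma$ put $xV_\bZ=gV_\bZ$. For $0<\eta\le\rho$ define the open set
\[
X(\rho,\eta)=\{x:\text{ some }0\ne v\in xV_\bZ\text{ has }\norm v<\rho,\ \dist(v,V_0)<\eta\}.
\]

\begin{theorem}\label{avoid}
There are $C,\alpha>0$ such that, for any $0<\eta\le\rho$ and almost every $\om$,
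\[
\limsup_{T\to\infty}\frac1T\big|\{t\in[0,T]:y_t\in X(\rho,\eta)\}\big|\le C(\rho^{D-1}\eta)^\alpha .
\]
\end{theorem}

Call $x$ \emph{$V_0$-Diophantine} if there is $c(x)>0$ such that
\begin{equation}\label{dio}
\dist(v,V_0)\ge c(x)\norm v^{-D}\qquad\text{for all }0\ne v\in xV_\bZ .
\end{equation}
Let $V^a$ be the space of vectors fixed by $\{a_t\}$. It is a proper subspace of $V$, because $\fg$ is simple.

\begin{definition}
A probability measure on $X$ is tame if $\log\sys$ is integrable, almost every $x$ is $\fp$-Diophantine (for $V=\fg$), and almost every $x$ is $V^a$-Diophantine for each constituent $V$ of $\bigwedge\fg$.
\end{definition}

We now introduce the Markov chain. Let $Z=\cO\times X$, and let each $i\in I$ act on $Z$ by the homeomorphism
\[
i\cdot(R,x)=\big(RO_i,\ a_{\tau_i}u(\pi Rb_i)x\big).
\]
A probability measure $\nu$ on $Z$ is \emph{stationary} if $\nu=\sum p_i\,i_*\nu$. Equivalently, $\bP\times\nu$ is invariant under $T(\om,z)=(\sigma\om,\om_1\cdot z)$. Every stationary measure is an integral of \emph{ergodic} ones, meaning those for which $\bP\times\nu$ is $T$-ergodic. Define
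\[
y(\om,R,x)=u(\pi RY(\om))x .
\]
Since $Y(\om)=\phi_{\om_1}(Y(\sigma\om))$ and $A_t$ acts on $\fg_1$ by $e^t$, we have
\begin{equation}\label{equivariance}
y(T(\om,z))=a_{\tau_{\om_1}}y(\om,z).
\end{equation}
So a stationary $\nu$ gives an $a_t$-invariant probability measure on $X$, namely
\[
\nu^\flat=\frac1{\bar\tau}\int\!\!\int_0^{\tau_{\om_1}}\delta_{a_\theta y(\om,z)}\,d\theta\,d(\bP\times\nu)(\om,z).
\]

\begin{theorem}\label{rigid}
If $\nu$ is stationary and $\nu^\flat$ is tame, then $\nu^\flat=m_X$.
\end{theorem}

Theorems \ref{avoid} and \ref{rigid} are proved in \S\ref{sec avoid} and \S\ref{sec rigid}.

\subsection{Proofs}
\begin{proof}[Proof of Theorem \ref{main}]
Let $m_T=\frac1T\int_0^T\delta_{y_t}dt$. We first show that, almost surely, every limit of $m_T$ is tame. Apply Theorem \ref{avoid} with $V=\bR^d$, $V_0=0$, $\rho=1$ and $\eta=2^{-j}$. It shows that no mass escapes and that $\log\sys$ is integrable for every limit. For the other pairs $(V,V_0)$ in the definition of tameness, it shows that every limit gives the open set $X(2^j,2^{-jD})$ measure at most $C2^{-j\alpha}$. By the Borel--Cantelli lemma almost every $x$ lies in only finitely many of these sets, which implies \eqref{dio}.

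Next we show that, almost surely, every limit has the form $\nu^\flat$. Put
\[
R_k=O_{\om_1}\cdots O_{\om_k},\qquad x_k=a_{t_k}u(\phi_{\om_1\dots\om_k}(0))x_0,\qquad z_k=(R_k,x_k).
\]
Then $z_k$ depends only on $\om_1,\dots,\om_k$, and
\[
x_{k+1}=a_{\tau_{\om_{k+1}}}u\big(e^{-t_k}A_{t_k}R_kb_{\om_{k+1}}\big)x_k,\qquad
y_{t_k}=u\big(e^{-t_k}A_{t_k}R_kY(\sigma^k\om)\big)x_k .
\]
By \eqref{flatten},
\begin{equation}\label{asymptotic}
\dist(z_{k+1},\om_{k+1}\cdot z_k)\to0,\qquad\dist\big(y_{t_k},y(\sigma^k\om,z_k)\big)\to0 .
\end{equation}
Consider the measures $\frac1N\sum_{k<N}\delta_{(\sigma^k\om,z_k)}$. They lose no mass, because $y_t$ stays at bounded distance from $x_k$ for $t_k\le t\le t_{k+1}$. Their limits are $T$-invariant by \eqref{asymptotic}.

Let $f$ be a function on $\Omega$ which depends on the first $J$ digits, and let $h\in C_c(Z)$. The bounded variables $(f(\sigma^k\om)-\bE f)h(z_k)$ are orthogonal when their indices differ by at least $J$, so their averages tend to $0$ almost surely. Using countably many $f$ and $h$, we see that almost surely every limit is a product $\bP\times\nu$, and $\nu$ is then stationary. Now cut $[0,T]$ at the times $t_k$. By \eqref{asymptotic} and $t_k/k\to\bar\tau$, every limit of $m_T$ equals $\nu^\flat$ for such a $\nu$.

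By Theorem \ref{rigid}, the only limit of $m_T$ is $m_X$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{null}]
Take $x_0=\bZ^d$. An equidistributed orbit is unbounded, so $Y\notin\mathrm{BA}(r,s)$. For $c<1$, the lattices with no nonzero vector of supremum norm at most $c$ form an open set containing $\bZ^d$. The orbit visits this set at arbitrarily large times, so $Y\notin\mathrm{DI}(r,s)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{littlewood}]
Here $n=1$. By Fubini's theorem, almost every $y$ satisfies the conclusion of Theorem \ref{main}, with $x_0=\bZ^d$, for Lebesgue almost every $r$ with $\sum r_i=1$. Fix such a $y$. Choose $\delta<\frac14$ with $(2\delta)^{m+1}<\eps$, and let $X'$ be the open set of lattices which meet $(\delta,2\delta)^{m+1}$.

Integrate over $r$ and use Fatou's lemma. For large $T$, the set of $\mathbf t\in\bR_{>0}^m$ with $\sum \mathbf t_i\le T$ and
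\[
\diag\big(e^{\mathbf t_1},\dots,e^{\mathbf t_m},e^{-\sum \mathbf t_i}\big)u(y)\bZ^d\in X'
\]
has volume $\gg T^m$. Each such $\mathbf t$ gives an integer $1\le q\le e^T$ with $q\prod\langle qy_i\rangle<\eps$ and $e^{\mathbf t_i}\langle qy_i\rangle\in(\delta,2\delta)$ for all $i$. A single $q$ accounts for volume at most $(\log2)^m$.
\end{proof}

\section{Proof of Theorem \ref{avoid}}\label{sec avoid}
Write $x_0=g_*\Gamma$. Call a word $\bi$ \emph{$(t,\Lambda)$-spread} if
\[
\sup_{Y\in K_\bi}\norm{a_tu(Y)g_*\Delta}\ge\Lambda\qquad\text{for every proper multivector }\Delta\text{ of }V_\bZ .
\]
For $t\ge0$ let $\cB_t$ be the partition of $\Omega$ into the cylinders $[\om_1\dots\om_k]$, where $k$ is minimal with $t_k\ge t$. These partitions become finer as $t$ grows.

\begin{lemma}\label{spread}
There are $C,\alpha,c>0$ such that, if $\bi$ is $(t,\rho/\eta)$-spread, then
\[
\bP\big(y_t\in X(\rho,\eta)\mid[\bi]\big)\le C(\rho^{D-1}\eta)^\alpha .
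\]
The empty word is $(t,ce^{ct})$-spread for all $t\ge0$.
\end{lemma}

\begin{proof}
Choose a hyperplane containing $V_0$ and put $b=(\rho/\eta)^{1/D}\ge1$. Let $S\in\SL(V)$ act by $b^{-1}$ on the hyperplane and by $b^{D-1}$ on its orthogonal complement. Every exterior power of $S^{-1}$ has norm at most $\rho/\eta$. So $h(Y)=Sa_tu(Y)g_*$ satisfies the hypothesis of Theorem \ref{KM}. If $y_t\in X(\rho,\eta)$, then $h(Y(\om))V_\bZ$ contains a nonzero vector shorter than
\[
\rho b^{-1}+\eta b^{D-1}=2(\rho^{D-1}\eta)^{1/D}.
\]
This proves the first assertion. For the second, a proper multivector has a nonzero component in the lattice of some constituent. The norm of this component is bounded below, and Lemma \ref{expansion} applies to it.
\end{proof}

The next lemma says that very short cylinders are also spread, with few exceptions.

\begin{lemma}\label{two scales}
Fix $\Lambda\ge1$. For $t\ge1$ let $\cE_t$ be the union of the cylinders in $\cB_{t-\sqrt t}$ whose words are not $(t,\Lambda)$-spread. Then $\int_1^\infty\bP(\cE_t)\,dt<\infty$.
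\end{lemma}

\begin{proof}
Implied constants may depend on $\Lambda$. Let $\bi$ be such a word. For some proper multivector $\Delta$, the polynomial map $f(Y)=a_tu(Y)g_*\Delta$ is bounded by $\Lambda$ on $K_\bi$. By Lemma \ref{good} and the equivalence of norms, $f\circ\phi_\bi$ is $O(1)$ on any fixed ball. The ratio of $\phi_\bi$ is comparable to $e^{\sqrt t-t}$. Hence $f=O(1)$ on the $e^{\sqrt t-t}$-neighbourhood of $K_\bi$.

Fix a unit vector $Y_1\in\fg_1$. For $Y\in K_\bi$ and $|\theta|\le e^{\sqrt t}$ we obtain
\[
u(\theta Y_1)f(Y)=f(Y+e^{-t}\theta Y_1)=O(1).
\]
The left side is a polynomial in $\theta$ of bounded degree. Its linear coefficient, which is the Lie algebra action $Y_1\cdot f(Y)$, is therefore $O(e^{-\sqrt t})$.

Choose a constituent $V'$ in which $\Delta$ has a nonzero component, and let $V_0'$ be the kernel of $Y_1$ on $V'$. This is a proper subspace, because $\fg$ is simple. We have shown that for every $\om\in[\bi]$ the lattice $y_tV'_\bZ$ contains a nonzero vector of norm $O(1)$ within $O(e^{-\sqrt t})$ of $V_0'$.

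Apply Lemma \ref{spread} to $(V',V_0')$ and the empty word. This is allowed for large $t$, since then $e^{\sqrt t}\le ce^{ct}$. There are finitely many constituents, so $\bP(\cE_t)=O(e^{-\alpha'\sqrt t})$ for some $\alpha'>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{avoid}]
Let $F_t$ be the indicator function of the union of those cylinders in $\cB_{t+\sqrt t}$ which meet $\{y_t\in X(\rho,\eta)\}$. On one such cylinder the points $y_t$ differ by elements $u(Y)$ with $\norm Y=O(e^{-\sqrt t})$. So for large $t$,
\[
1_{X(\rho,\eta)}(y_t)\le F_t\le1_{X(2\rho,2\eta)}(y_t).
\]
Put $F'_t=\bE(F_t\mid\cB_{t-\sqrt t})$, and take $\Lambda=\rho/\eta$ in Lemma \ref{two scales}. By Lemma \ref{spread}, for large $t$ we have $F_t'\le C(2^D\rho^{D-1}\eta)^\alpha$ outside $\cE_t$. By Lemma \ref{two scales}, almost every $\om$ belongs to $\cE_t$ only for a set of $t$ of finite measure.

It remains to compare $F_t$ with $F'_t$. For $t,t'\in[1,T]$ with $|t-t'|\ge2\sqrt T$, the variables $F_t-F_t'$ and $F_{t'}-F'_{t'}$ are orthogonal. Hence $\frac1T\int_1^T(F_t-F_t')\,dt$ has second moment $O(T^{-1/2})$. It tends to $0$ almost surely along $T=j^4$, and then along all $T$ because the integrand is bounded.
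\end{proof}

\section{Proof of Theorem \ref{rigid}}\label{sec rigid}
\subsection{Preparations}
Tameness passes to almost every ergodic component, so we assume that $\nu$ is ergodic. Each $i\in I$ acts invertibly on $Z$. Therefore the natural extension of $\bP\times\nu$ is a $T$-invariant ergodic measure $\lambda_0$ on $I^\bZ\times Z$. Under $\lambda_0$ the sequence $(\om_k)_{k\ge1}$ has law $\bP$ and is independent of $((\om_k)_{k\le0},z)$. The symbols $Y(\om)$ and $y(\om,z)$ refer to the positive digits of $\om$.

Form the suspension of $\lambda_0$ under the roof $\tau_{\om_1}$. Its points are $(\om,R,x,\theta)$ with $0\le\theta<\tau_{\om_1}$. We use the coordinates
\[
b=(\om,R,\theta)\in B=I^\bZ\times\cO\times[0,\max\tau_i],\qquad y=a_\theta u(\pi RY(\om))x\in X .
\]
By \eqref{equivariance} the suspension flow has the form $T_t(b,y)=(T_tb,a_ty)$. Let $\lambda$ be its invariant probability measure on $B\times X$. It is ergodic and projects to $\nu^\flat$ on $X$, so we are in the setting of \S\ref{leafwise}.

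In the original coordinates, $(\om_k)_{k\ge2}$ is independent of everything else. Since $u(\fg_1)$ is central in $U^+$, an element $h\in U^+$ acts in those coordinates by $x\mapsto a_{-\theta}ha_\theta x$, which does not involve $\om$.

Given $\zeta=(b,y)$, let $\zeta^*$ be obtained by replacing $(\om_k)_{k\ge2}$ with an independent sequence $\om^*$ of law $\bP$, keeping the other original coordinates. If $\zeta$ has law $\lambda$, then so does $\zeta^*$, and by (L3)
\begin{equation}\label{resample}
\Psi(\zeta^*)=\Psi(\zeta)\quad\text{almost surely.}
\end{equation}
The $X$-coordinate of $\zeta^*$ is
\begin{equation}\label{shift}
u(Y^*)y,\qquad\text{where }\ Y^*=e^\theta\pi R\big(\phi_{\om_1}(Y(\om^*))-Y(\om)\big)\in\fg_1 .
\end{equation}

\subsection{Proofs}
The theorem will follow from the next lemma.

\begin{lemma}\label{drift}
The measure $\lambda$ is invariant under a nontrivial closed connected subgroup $W<U^+$ which is normalized by $\{a_t\}$.
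\end{lemma}

\begin{proof}[Proof of Theorem \ref{rigid}]
By Lemma \ref{drift}, $\nu^\flat$ is $W$-invariant. For $g\in G$ let $\mathbf H_g$ be the smallest algebraic $\bQ$-subgroup containing $g^{-1}Wg$. Then $\mathbf H_{a_tg}=\mathbf H_g$, and $\mathbf H_{g\gamma}=\gamma^{-1}\mathbf H_g\gamma$ for $\gamma\in\Gamma$.

Suppose that $\nu^\flat\ne m_X$. By Theorem \ref{ratner}, the $a_t$-invariant set of $x=g\Gamma$ with $\mathbf H_g\ne\SL_d$ has positive measure. On this set let $\Delta_g$ be the wedge of a basis of $\operatorname{Lie}(\mathbf H_g)\cap\fg_\bZ$. It is a proper multivector, and $v(x)=\pm g\Delta_g$ depends only on $x$. We have $v(a_tx)=a_tv(x)$. As $a_t$ is diagonalizable with positive eigenvalues, Poincar\'e recurrence forces $v(x)$ to be fixed by $\{a_t\}$ almost everywhere.

Project to a constituent $V$ of $\bigwedge\fg$ in which $\Delta_g$ has a nonzero component. We get a nonzero vector of $xV_\bZ$ lying in $V^a$. This contradicts tameness.
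\end{proof}

To prove Lemma \ref{drift} we need pairs of typical points on a common stable leaf which are pulled apart when the future digits are changed. This is where the $\fp$-Diophantine condition is used.

\begin{lemma}\label{pairs}
There is a random pair $(\om,R,x)$, $(\om',R',x')$, each member having law $\lambda_0$, with the following properties. Almost surely $\om_k=\om'_k$ for all $k\ge1$, $R=R'$, and
\[
y(\om',R',x')=\exp(w)\,y(\om,R,x)
\]
for a random $w\in\fu^-$. With positive probability, $[w,\fg_1]\ne0$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{drift}]
The two points of Lemma \ref{pairs} have the same roof. Suspending them with a common $\theta$, we get a pair $(\zeta,\zeta')$ with marginals $\lambda$. Its members have the same $R$, the same $\theta$ and the same positive digits, and $y'=\exp(w)y$ with $w\in\fu^-$. Again $[w,\fg_1]\ne0$ with positive probability. Note that
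\begin{equation}\label{converge}
\dist(T_t\zeta,T_t\zeta')\to0\qquad(t\to\infty).
\end{equation}

\emph{Step 1: choosing the ratio of two times.} Write $w=\sum_{0<\chi\le1}w_\chi$ with $w_\chi\in\fg_{-\chi}$. Define polynomial maps $Q_\chi:\fg_1\to\fu^+$ and numbers $\kappa_\chi$ by
\begin{align*}
Q_\chi(Y)&=[Y,w_\chi]\in\fg_{1-\chi}, &\kappa_\chi&=\chi/(1-\chi) &&(0<\chi<1),\\
Q_1(Y)&=\tfrac12[Y,[Y,w_1]]=-Yw_1Y\in\fg_1, &\kappa_1&=1.
\end{align*}
If $w_1\ne0$, then $Q_1$ does not vanish at the transpose of $w_1$. So whenever $[w,\fg_1]\ne0$, some $Q_\chi$ is not identically zero. There are finitely many $\chi$. Hence there are a non-random $\kappa>0$ and an event $\cE$ of positive probability on which
\[
\min\{\kappa_\chi:Q_\chi\not\equiv0\}=\kappa .
\]
Put $Q=\sum_{\kappa_\chi=\kappa}Q_\chi$. On $\cE$ this polynomial is not identically zero, because its summands take values in different weight spaces.

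\emph{Step 2: changing the future.} For $\ell>0$ put
\[
\zeta_\ell=T_{\kappa\ell}\big((T_\ell\zeta)^*\big),\qquad\zeta'_\ell=T_{\kappa\ell}\big((T_\ell\zeta')^*\big),
\]
using the same independent sequence $\om^*$ for both. Since the times are not random, both points have law $\lambda$. By (L2) and \eqref{resample}, almost surely
\begin{equation}\label{same}
\Psi(\zeta_\ell)=\Psi(T_{(1+\kappa)\ell}\zeta),\qquad\Psi(\zeta'_\ell)=\Psi(T_{(1+\kappa)\ell}\zeta').
\end{equation}
The $B$-coordinates of $\zeta_\ell$ and $\zeta_\ell'$ differ only in digits in the remote past, so their distance tends to $0$. The element $Y^*=Y^*_\ell$ of \eqref{shift} is the same for both points, and it is bounded. Their $X$-coordinates therefore differ by $\exp(v_\ell)$, where $v_\ell=\Ad(a_{\kappa\ell}u(Y^*)a_\ell)w$. As no weight exceeds $1$,
\begin{align*}
v_\ell={}&\sum_\chi e^{-\chi(1+\kappa)\ell}w_\chi+e^{-\ell}[Y^*,w_1]\\
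&+\sum_{\chi<1}e^{(1-\chi)(\kappa-\kappa_\chi)\ell}Q_\chi(Y^*)+e^{(\kappa-1)\ell}Q_1(Y^*).
\end{align*}
Thus $v_\ell-Q(Y^*_\ell)\to0$ on $\cE$.

Given $(\zeta,\zeta')$, the element $Y_\ell^*$ is the image of $Y(\om^*)$ under an affine surjection $M\to\fg_1$. By \eqref{shift}, this map belongs to a compact family of surjections which does not depend on $\ell$. Apply Lemma \ref{good} to the composition of $\norm Q^2$ with this map. We obtain a compact set $\mathcal K\subset\fu^+\setminus\{0\}$ and $c>0$ such that, for every $\ell$, the event $\cE\cap\{Q(Y_\ell^*)\in\mathcal K\}$ has probability at least $c$.

\emph{Step 3: passing to the limit.} Let $J$ be a weak limit of the laws of $(\zeta_\ell,\zeta'_\ell)$ as $\ell\to\infty$. Both its marginals are $\lambda$. By Step 2 it gives measure at least $c$ to the closed set
\[
\{(\zeta,\exp(v)\zeta):\zeta\in B\times X,\ v\in\mathcal K\}.
\]
Let $\psi$ be a bounded measurable function of $\Psi$, viewed as a function on $B\times X$. Approximate it in $L^1(\lambda)$ by continuous functions of compact support. All the marginals involved equal $\lambda$, so the errors are uniform in $\ell$. Along the chosen sequence, \eqref{same} and \eqref{converge} give
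\begin{align*}
\int|\psi(\zeta)-\psi(\zeta')|\,dJ&=\lim\bE|\psi(\zeta_\ell)-\psi(\zeta_\ell')|\\
&=\lim\bE|\psi(T_{(1+\kappa)\ell}\zeta)-\psi(T_{(1+\kappa)\ell}\zeta')|=0 .
\end{align*}
So the two members of $J$-almost every pair have the same leafwise measure. With positive probability we therefore have $\Psi(\zeta)=\Psi(h\zeta)$, where $1\ne h\in U^+$ and both points lie in the conull set of (L1). Then $\Psi(\zeta)=\Psi(\zeta)h$, and Lemma \ref{stabilizer} completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{pairs}]
\emph{Step 1: construction of the pair.} By reduction theory we can choose measurably, for each $x\in X$, a representative $g(x)\in G$ with $\log\norm{g(x)^{\pm1}}\ll1+|\log\sys(x)|$. On $(I^\bZ\times Z,\lambda_0)$ let $g_k=g(y(T^k(\om,z)))$, and let $R_k$ be the $\cO$-coordinate of $T^k(\om,z)$. By \eqref{equivariance} there are $\gamma_k\in\Gamma$ with $a_{\tau_{\om_k}}g_{k-1}=g_k\gamma_k$. Thus
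\begin{equation}\label{cocycle}
\gamma^{(N)}:=\gamma_N\cdots\gamma_1=g_N^{-1}a_{t_N}g_0 .
\end{equation}
By tameness, $\log\norm{g_0^{\pm1}}$ is integrable. Hence $\log\norm{g_N^{\pm1}}=o(N)$ almost surely. Moreover $\xi_k=(\om_k,\gamma_k)$ has finite entropy, because $\log\norm{\gamma_k}$ is integrable and norm balls in $\Gamma$ grow polynomially.

If two typical points have the same $(\xi_j)_{j\ge1}$, then
\[
a_{t_N}g_0'g_0^{-1}a_{-t_N}=g'_Ng_N^{-1}
\]
grows subexponentially, so $g_0'g_0^{-1}\in LU^-$. Hence the coset $LU^-g_k$ is a function of $(\xi_j)_{j>k}$. Let $\hat g_k$ be its image under a fixed Borel section, and define $l_k\in L$ by $g_k\in l_kU^-\hat g_k$. From
\[
g_{k-1}\in l_kU^-a_{-\tau_{\om_k}}\hat g_k\gamma_k
\]
we see that $l_k^{-1}l_{k-1}$ is a function of $(\xi_j)_{j\ge k}$. So is $R_k^{-1}R_{k-1}=O_{\om_k}^{-1}$. Thus Lemma \ref{neutral} applies with $c_k=(l_k,R_k)$.

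Take two copies of $\lambda_0$ which are conditionally independent over $\cF_0$. They have the same positive digits and the same $R$, and $g_0'g_0^{-1}=\exp(w)\in U^-$. Suppose, for a contradiction, that $[w,\fg_1]=0$ almost surely.

\emph{Step 2: the expanded subspace has zero dimension.} Put $E_k=g_k^{-1}E$, so that $\gamma^{(N)}E_0=E_N$. By our assumption $\exp(w)$ commutes with $\fg_1$, hence preserves $E$. So $E_0'=E_0$ almost surely. This means that $E_0$ is $\cF_0$-measurable, and by stationarity $E_N$ is $\cF_N$-measurable.

On the other hand, by \eqref{cocycle}, $\gamma^{(N)}$ differs from $a_{t_N}$ by two factors of distortion $e^{o(N)}$. Consider the ellipsoid onto which $\gamma^{(N)}$ maps the unit ball. There is $c>0$ such that, with probability tending to $1$, the span of its $\dim E$ longest axes is within $e^{-cN}$ of $E_N$.

Let $\cD_j$ be a partition of the Grassmannian into $e^{O(j)}$ cells of diameter at most $e^{-j}$, such that each ball of radius $e^{-j}$ meets $O(1)$ cells. With $N=\lceil j/c\rceil$, the preceding paragraph gives $H(\cD_j(E_N)\mid\xi_1,\dots,\xi_N)=o(j)$. By Lemma \ref{neutral},
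\[
H(\cD_j(E_N))\le \mathrm I(\xi_1,\dots,\xi_N;\cF_N)+o(j)=o(j).
\]
All the $E_k$ have the same law. So there are sets $\mathcal A_j$, each a union of $e^{o(j)}$ cells of $\cD_j$, with $\lambda_0(E_k\in\mathcal A_j)\to1$ uniformly in $k$.

\emph{Step 3: the matrix $\gamma^{(N)}$ takes few values.} Being $\fp$-Diophantine is an $a_t$-invariant property, so $g_0\Gamma$ has it almost surely. Put $\eps=\bar\tau/10$. Let $\cG_N$ be the event that
\[
\norm{g_0^{\pm1}}\le C_0,\quad\norm{g_N^{\pm1}}\le e^{\eps N},\quad|t_N-\bar\tau N|\le\eps N,\quad E_0,E_N\in\mathcal A_{C_1N},
\]
and that $g_0\Gamma$ satisfies \eqref{dio} for $\fp$ with constant $C_0^{-1}$. We fix $C_0$ so large that, for any integer $C_1\ge1$, we have $\lambda_0(\cG_N)\ge\frac12$ for all large $N$.

On $\cG_N$ the matrices $(\gamma^{(N)})^{\pm1}$ have norm $e^{O(N)}$. Take two points of $\cG_N$ for which the subspaces $E_0$ lie in one cell of $\cD_{C_1N}$, and so do the subspaces $E_N$. Let $\gamma,\tilde\gamma$ be their values of $\gamma^{(N)}$, and put $\delta=\tilde\gamma^{-1}\gamma$. Then $\delta$ moves the subspace $E_0$ of the first point by at most $e^{O(N)-C_1N}$. So the vector
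\[
v=g_0\big(d\,\delta-\operatorname{tr}(\delta)I_d\big)g_0^{-1}\in\Ad(g_0)\fg_\bZ
\]
satisfies $\norm v\le e^{O(N)}$ and $\dist(v,\fp)\le e^{O(N)-C_1N}$. The implied constants do not depend on $C_1$. If $C_1$ is large enough, \eqref{dio} forces $v=0$ for large $N$, that is, $\delta=\pm I_d$. Fix such a $C_1$. Then $\gamma^{(N)}$ takes only $e^{o(N)}$ values on $\cG_N$.

\emph{Step 4: each value has small probability.} Condition on $z=(R,x)$ and put $Y=\pi RY(\om)$. On $\cG_N$ the element $h=u(-Y)g_0$ is a representative of $x$ of bounded norm, so it takes $O(1)$ values. Suppose that two points of $\cG_N$ have the same $z$, $h$ and $\gamma^{(N)}$, and mark the second with tildes. By \eqref{cocycle},
\[
\tilde g_Ng_N^{-1}=a_{\tilde t_N-t_N}\,u\big(e^{t_N}(\tilde Y-Y)\big).
\]
Hence $\|\tilde Y-Y\|\ll e^{4\eps N-t_N}\le e^{-\bar\tau N/2}$.

Now $Y(\om)$ is independent of $z$ and has law $\mu$. By Lemma \ref{good}, applied to affine functions, the conditional probability that $Y$ lies in a given set of this diameter is $O(e^{-\alpha\bar\tau N/2})$. Summing over the values of $h$ and $\gamma^{(N)}$ gives $\lambda_0(\cG_N)\to0$. This contradicts $\lambda_0(\cG_N)\ge\frac12$.
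\end{proof}

The proof uses an average over time and gives no rate, so it does not yield a weighted Khintchine theorem. It leaves the following question open.

\begin{question}
Let $\mu$ be a non-degenerate self-similar measure and let the weights be arbitrary. Does $\int f(a_tu(Y)x_0)\,d\mu(Y)$ converge to $\int f\,dm_X$ as $t\to\infty$? Is the convergence exponentially fast for smooth $f$ of compact support?
\end{question}

\appendix
\section{Proofs of the auxiliary lemmas}\label{appendix}

\begin{proof}[Proof of Lemma \ref{good}]
Suppose that a nonzero polynomial vanishes on $K$, and take such an $f$ of least degree. Its differential does not vanish identically on $K$, say it is nonzero at $Y(\om)$. A subsequence of $e^{t_k}f\circ\phi_{\om_1\dots\om_k}$ then converges to a nonconstant affine function which vanishes on $K$. This contradicts non-degeneracy, so $K$ is Zariski dense.

Hence $\norm f=\sup_K|f|$ is a norm on the polynomials of degree at most $k$. By finite dimensionality there is $c\in(0,1)$ with $\norm{f\circ\phi_i}\ge c\norm f$ for all $i$ and $f$. There is also $J$ such that every $f$ oscillates by at most $\frac12\norm f$ on each $K_\bi$ with $\bi$ of length $J$. For at least one such word, $|f|\ge\frac12\norm f$ on all of $K_\bi$.

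Apply this successively to $f\circ\phi_{\om_1\dots\om_{jJ}}$ for $j=0,1,\dots,N-1$. Each block of $J$ digits is the favourable word with conditional probability at least $(\min p_i)^J$. If this happens at least once, then $|f(Y(\om))|\ge\frac12c^{JN}\norm f$. Therefore
\[
\mu\big\{|f|<\tfrac12c^{JN}\norm f\big\}\le\big(1-(\min p_i)^J\big)^N,
\]
which proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{expansion}]
Let $V^+$ be the eigenspace of $\diag(nI_m,-mI_n)\in\fg$ with the largest eigenvalue, which is positive. Let $P$ be the projection to $V^+$ along the other eigenspaces. It commutes with $a_t$.

The block lower triangular subgroup preserves $\ker P$, and its product with $u(M)$ is dense in $G$. So if $Pu(Y)v=0$ for all $Y$, then $Gv\subset\ker P$, and $v=0$ by irreducibility. By Zariski density, $\sup_{Y\in K}\norm{Pu(Y)v}$ is therefore a norm on $V$.

It remains to see that $a_t$ expands $V^+$. Let $(\chi_1,\dots,\chi_d)$ be a weight of the diagonal subalgebra in $V^+$. Since $M$ annihilates $V^+$, the representation theory of $\mathfrak{sl}_2$ gives $\chi_i\ge\chi_{m+j}$ for all $i\le m$ and $j\le n$. These are not all equalities, because the top eigenvalue is positive. Hence
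\[
\sum_ir_i\chi_i-\sum_js_j\chi_{m+j}=\Big(\sum_ir_i\Big)^{-1}\sum_{i,j}r_is_j(\chi_i-\chi_{m+j})>0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{stabilizer}]
The set $S(\zeta)=\{h\in U^+:\Psi(\zeta)h=\Psi(\zeta)\}$ is a closed subgroup, and $S(T_t\zeta)=a_tS(\zeta)a_{-t}$ by (L2). By Poincar\'e recurrence its Lie algebra is a recurrent point for $\Ad(a_t)$ on a Grassmannian, hence a fixed point. So the identity component $S^\circ$ is normalized by $a_t$.

The groups $S$ and $S^\circ$ agree near the identity, and conjugation by $a_t$ expands $U^+$. Thus $a_tSa_{-t}\to S^\circ$ in the Chabauty topology as $t\to\infty$, and recurrence gives $S=S^\circ$. By ergodicity $S(\zeta)$ is almost surely a fixed group $W$, which is nontrivial by hypothesis.

Right translation by $W$ multiplies a representative of $\Psi(\zeta)$ by a character. Along the flow the derivative of this character tends to $0$, so by recurrence the character is trivial.

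By (L1), $S(h\zeta)=hS(\zeta)h^{-1}$. So $\Psi(\zeta)$ is almost surely carried by the normalizer of $W$ in $U^+$. There the left and right cosets of $W$ coincide, and conjugation preserves the Haar measure of $W$. Hence $\Psi(\zeta)$ is also left invariant under $W$, and (L4) applies.
\end{proof}

\begin{proof}[Proof of Lemma \ref{neutral}]
Let $h=H(\xi_0\mid\xi_{>0})=\lim\frac1NH(\xi_1,\dots,\xi_N)$. The $\sigma$-algebra $\cF_{k-1}$ is generated by $\cF_k$ and $\xi_k$. So $H(\xi_1,\dots,\xi_N\mid\cF_N)=NH(\xi_0\mid\cF_0)$, and it suffices to show that $H(\xi_0\mid\cF_0)\ge h$. By martingale convergence, it is enough to prove
\[
H(\xi_0\mid\xi_{>0},\cQ(c_0))\ge h
\]
for each finite partition $\cQ$ of the group whose boundary is null for the law of $c_0$.

Use a right invariant metric. Let $\hat c$ be a function of $c_0$ with finitely many values which is within $\eps$ of $c_0$ with probability at least $1-\eps$. For $k\ge0$ we have $c_{-k}=c_0l$, where $l$ is a function of $\xi_{>-k}$. Hence $\cQ(\hat cl)=\cQ(c_{-k})$ outside an event whose probability tends to $0$ with $\eps$, uniformly in $k$. By Fano's inequality, $H(\cQ(c_{-k})\mid\xi_{>-k},\hat c)\le\eps'$, where $\eps'\to0$ as $\eps\to0$. Therefore
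\begin{align*}
Nh=H(\xi_{-N+1},\dots,\xi_0\mid\xi_{>0})&\le H(\hat c)+\sum_{k=0}^{N-1}H(\xi_{-k}\mid\xi_{>-k},\hat c)\\
&\le H(\hat c)+N\big(H(\xi_0\mid\xi_{>0},\cQ(c_0))+\eps'\big).
\end{align*}
Divide by $N$, let $N\to\infty$, and then let $\eps\to0$.
\end{proof}

\end{document}
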